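\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#1 #3}
\theoremstyle{named}
\newtheorem*{namedthm}{Theorem}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\wt{\widetilde}

\begin{document}
\title{Fluctuations of characters on long cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kerov's central limit theorem asserts that the characters of a Plancherel random
representation of $S_n$ on cycles of fixed lengths are asymptotically independent
and Gaussian. We find the joint limit law for cycles of length $n^{\gamma+o(1)}$,
$\frac13\le\gamma<\frac12$.

For $\gamma>\frac13$ the limit is a stable sequence of index
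$2\sqrt{\gamma/(4\gamma-1)}$ with dependent terms, and a typical character is smaller
than its root mean square by a power of $n$. At $\gamma=\frac13$ the limit is Gaussian,
and its variance falls from Kerov's value to zero across an explicit window.
\end{abstract}

\section{Overview}

\subsection{Kerov's theorem}

Let $\lambda\vdash n$ be sampled from the Plancherel measure $\dim^2\lambda/n!$. Let
$\widehat\chi_\lambda(k)$ be the value of its character on a cycle of length $k$,
divided by $\dim\lambda$. By the orthogonality of characters,
\[ X(k)=n^{k/2}\,\widehat\chi_\lambda(k) \]
has mean zero and variance $(1+o(1))k$ whenever $2\le k=o(\sqrt n)$. Kerov
\cite{K93} proved that
\begin{equation}\label{eq:kerov}
\big(X(k)/\sqrt k\big)_{k\ge2}\longrightarrow (g_k)_{k\ge 2}~,
\end{equation}
where the $g_k$ are independent standard Gaussian variables; see \cite{Hora,IO,Sn06}
for other proofs and extensions. These variables are the Fourier modes of the
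fluctuations of the Young diagram. As explained by Sodin \cite{Sod}, the
linearised Markov correspondence carries them to the fluctuations of the transition
measure, where they play the part of traces of Chebyshev polynomials of a random
matrix.

In these results $k$ is fixed, so only the global scale of the diagram is seen.
For growing $k$, the bound of F\'eray and \'Sniady \cite{FS} gives
$|X(k)|\le C^k\sqrt n$ for typical $\lambda$ and $k\le\sqrt n$. The formula for the
variance might suggest that (\ref{eq:kerov}) persists up to $k=o(\sqrt n)$. We show
that a different limit law takes over much earlier.

\subsection{Long cycles}

Denote
\begin{equation}\label{eq:scales}
\eta=\frac{\sqrt n}{k}~,\qquad L=\frac k\eta=\frac{k^2}{\sqrt n}~,\qquad \ell=\log L~.
\end{equation}

\begin{namedthm}[\ref{s:stable}]
Let $k=n^{\gamma+o(1)}$ with $\frac13<\gamma<\frac12$, and set
\[ \alpha=2\sqrt{\frac{\gamma}{4\gamma-1}}\in(\sqrt2,2)~,\qquad
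b=\frac1L\exp\sqrt{2\ell\,\log\big(k/\sqrt\ell\big)}~. \]
There is $c_\alpha\in(0,\infty)$, depending only on $\alpha$, such that for any
finitely supported real sequence $(\tau_j)_{j\in\mathbb Z}$
\begin{equation}\label{eq:main}
\E\exp\Big\{\frac ib\sum_j\tau_jX(k+j)\Big\}\longrightarrow
\exp\Big\{-c_\alpha\int_0^\pi\Big|\sum_j\tau_je^{ij\phi}\Big|^\alpha
(\sin\phi)^{\alpha-\alpha^2/2}\,d\phi\Big\}~.
\end{equation}
In particular, $X(k)/b$ converges to a non-degenerate symmetric $\alpha$-stable law.
\end{namedthm}

Three features of (\ref{eq:kerov}) are thus lost. The limit is not Gaussian. The
normalisation
\[ b=n^{\sqrt{\gamma(4\gamma-1)}-2\gamma+\frac12+o(1)} \]
is smaller than the standard deviation $\sqrt k$ by a power of $n$; as
$\gamma\uparrow\frac12$, its exponent approaches that of $k^{\sqrt2-1}$. Finally,
different cycle lengths are no longer independent. The limit is a harmonisable stable
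sequence \cite[Chapter 6]{ST}, that is, a superposition of countably many pure tones
with random frequencies. At $\alpha=2$ the right-hand side of (\ref{eq:main}) would
describe independent Gaussian variables.

The second theorem describes the passage between the two regimes. Let
$\psi(r)=\P\{g>r\}$ be the standard Gaussian tail; it is an entire function.

\begin{namedthm}[\ref{s:crit}]
Let $k=n^{1/3+o(1)}$, and assume that
$(\log k-\frac13\log n)/\sqrt{\log n}\to\varsigma\in[-\infty,\infty]$. Then
$(X(k+j)/\sqrt k)_{j\in\mathbb Z}$ converges in finite-dimensional distributions to
independent centred Gaussian variables of variance $\psi(\varsigma\sqrt{27/2})$.
\end{namedthm}

\medskip\noindent
Here is the mechanism, informally. The character is a contour integral, taken at a
distance of about $\eta$ from the real axis. The integrand is the exponential of an
increment, over a distance $k$, of the log-correlated field which describes the
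fluctuations of the diagram. The contour consists of about $k$ pieces, each of which
contributes $L^{-1}e^{\sqrt\ell g}$ times a random phase. The largest piece reaches
$\sqrt k$ when $k\approx L^2$, that is, when $k\approx n^{1/3}$.

For independent terms this is the Gaussian-to-stable transition of the random energy
model \cite{BKL,BBM,KK}; see \cite{MRV} for a branching counterpart. Related losses
with respect to the root mean square occur for random multiplicative functions
\cite{Har} and for the holomorphic multiplicative chaos \cite{NPS,AN}.

The difficulty is to justify the replacement of the diagram by a Gaussian field. The
integral exhibits cancellation by a power of $n$, so an approximation of the integrand
does not suffice. Moreover, near the edges the contour passes within a particle
spacing of the poles. In Section~\ref{S:growth} we couple Plancherel growth with a
white noise, using a local form of the linearisation in \cite{Sod}. In
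Section~\ref{S:red} we compare martingale increments, which takes care of the
cancellation, and treat the edges by an exact change of measure. The resulting
Gaussian integral is analysed in Section~\ref{S:lim}.

\section{Plancherel growth}\label{S:growth}

\subsection{Diagrams and characters}

\subsubsection{}\label{conv}
From now on $k=n^{\gamma+o(1)}$ with $\frac13\le\gamma<\frac12$. If $\gamma=\frac13$, we
set $\alpha=2$ and $b=\sqrt k$. In all cases
\begin{equation}\label{eq:exps}
k=L^{\alpha^2/2+o(1)}~,\qquad \eta=L^{\alpha^2/2-1+o(1)}\le n^{1/6+o(1)}~,\qquad
b=L^{\alpha-1+o(1)}~.
\end{equation}
In the proofs the size of the partition is called $m$, whereas $n=m+\sqrt m\log m$ is
the time horizon of the growth process. This changes $n^{k/2}$ and $b$ by factors
$1+o(1)$, and does not change $\varsigma$.

Let $h=n^\delta$, where $\delta>0$ is sufficiently small in terms of $\gamma$. An event
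is \emph{overwhelming} if its complement has probability $O(n^{-D})$ for every $D$. We
write $A\prec B$, or $A=O_\prec(B)$, if for every $\epsilon>0$ the inequality
$|A|\le n^\epsilon B$ holds on an overwhelming event, simultaneously for all the values
of the parameters. We write $A\lesssim B$ for $A\le CB$.

\subsubsection{}\label{def}
We refer to \cite{Kbook,Bi,IO} for the facts in this paragraph. Let $\omega_\lambda$ be
the continual diagram of $\lambda$, and let $\mu_\lambda$ be its transition measure. They
are related by the Markov correspondence
\begin{equation}\label{eq:markov}
G_\lambda(z)=\int\frac{d\mu_\lambda(c)}{z-c}
=\exp\Big\{-\frac12\int\log(z-x)\,d\omega_\lambda'(x)\Big\}~.
\end{equation}
The points $\lambda_i-i+\frac12$ are called particles, and the other points of
$\mathbb Z+\frac12$ are called holes. Set
\[ \Phi_\lambda(z)=\Gamma(z+\tfrac12)\prod_{\square\in\lambda}
\frac{z-c(\square)+\frac12}{z-c(\square)-\frac12}~, \]
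where $c(\square)$ is the content. Then $1/\Phi_\lambda$ is entire, its zeros are simple
and lie at the particles, and
$G_\lambda(z)=\Phi_\lambda(z-\frac12)/\Phi_\lambda(z+\frac12)$. For
$y\in\mathbb Z+\frac12$, let
\[ R^k(z)=\frac{\Phi_\lambda(z)}{\Phi_\lambda(z-k)}~,\qquad
T^k_y(\lambda)=-\frac{1}{k\,n^{k/2}}\operatorname*{Res}_{z=y}R^k(z)~. \]
The function $R^k$ is rational. The residue vanishes unless $y$ is a particle and $y-k$
is a hole. In that case, let $\lambda^-$ be obtained by moving the particle from $y$ to
$y-k$, i.e.\ by removing a rim hook. The formula of Frobenius reads
\begin{equation}\label{eq:frob}
T^k_y=\pm\frac{|\lambda|!\,\dim\lambda^-}{n^{k/2}\,|\lambda^-|!\,\dim\lambda}~,\qquad
\sum_yT^k_y=\frac{|\lambda|!}{n^{k/2}(|\lambda|-k)!}\,\widehat\chi_\lambda(k)~.
\end{equation}
Adding a box of content $c$ multiplies $R^k(z)$ by $1+\kappa^k(z,c)$, where
\begin{equation}\label{eq:kappa}
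\kappa^k(z,c)=\frac k{k-1}\Big[\frac1{z-\frac12-c}-\frac1{z-k+\frac12-c}\Big]~.
\end{equation}

\subsubsection{}\label{growth}
Let $\Pi$ be a Poisson process of unit intensity on $[0,\infty)\times[0,1]$, and let
$\wt\Pi=\Pi-dt\,du$. Start from $\lambda_0=\varnothing$. At each point $(t,u)$ of $\Pi$
add the box of content $c_t(u)$, where $c_t$ is the quantile function of
$\mu_{\lambda_{t-}}$. This is Plancherel growth in continuous time. At the time
$\mathsf t_m$ of the $m$-th jump the diagram has the Plancherel distribution, and
$\lambda_t$ has the law $\P_t(\lambda)=e^{-t}t^{|\lambda|}(\dim\lambda/|\lambda|!)^2$. We
write $\omega_t,\mu_t,G_t,\Phi_t,R^k_t$ for the objects associated with $\lambda_t$.

By (\ref{eq:frob}),
\begin{equation}\label{eq:tilt}
\P_t(\lambda)\,T^k_y(\lambda)^2=(t/n)^k\,\P_t(\lambda^-)~.
\end{equation}
A diagram has at most $|\lambda|$ removable and at most $|\lambda|+k$ addable rim hooks
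of length $k$, whence
\begin{equation}\label{eq:crude}
\E\Big(\sum_y|T^k_y(\lambda_t)|\Big)^2\lesssim n^2(t/n)^k~,\qquad t\le n~.
\end{equation}
Let $\mathcal L$ be the generator. Integrating (\ref{eq:kappa}) against $\mu_\lambda$, we
get $\frac1k\mathcal LR^k(z)=\frac1{k-1}[R^{k-1}(z-1)-R^{k-1}(z)]$, and therefore
\begin{equation}\label{eq:gen}
\mathcal LT^k_y=n^{-1/2}\big(T^{k-1}_{y-1}-T^{k-1}_y\big)~.
\end{equation}

\subsection{The limit shape on small scales}

\subsubsection{}\label{rig}
Let $\Omega_t(x)=\frac1\pi\int_0^\pi|x-2\sqrt t\cos\theta|\,d\theta$ be the
Logan--Shepp--Vershik--Kerov diagram. Its transition measure $\bar\mu_t$ is the
semicircle law on $[-2\sqrt t,2\sqrt t]$. The Cauchy transform of $\bar\mu_t$ is
$1/w_t(z)$, where $w=w_t(z)$ is defined by $z=w+t/w$, $|w|>\sqrt t$. The next lemma is
close to the estimates of \cite{BS}; we need it uniformly up to the edges.

\begin{lemma*}
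$\sup_x|\omega_t(x)-\Omega_t(x)|\prec1$ for $0\le t\le n$.
\end{lemma*}

\begin{proof}
Both functions are increasing in $t$ and Lipschitz in $x$, so it suffices to consider
integer $t\ge1$ and integer $|x|\le2n$. Then $\omega_t(x)=x+2N$, where $N$ is the number
of particles to the right of $x$. Let $a=2\sqrt t$ and $J_l=J_l(a)$. The particles
$i+\frac12$ form a determinantal process \cite{BOO,Joh} with the projection kernel
\[ K(i,j)=\frac a2\,\frac{J_i'J_j-J_iJ_j'}{i-j}-\frac{J_iJ_j}2\quad(i\ne j)~,\qquad
K(i,i)=\sum_{l>i}J_l^2~. \]

Hence $\E\omega_t(x)=\sum_l|l-x|J_l^2$. The distribution $(J_l^2)$ has the characteristic
function $J_0(2a\sin\frac\xi2)$, and $a\cos\theta$ has the characteristic function
$J_0(a\xi)$. For $0<\xi\le1$ these differ by at most $C(a\xi)^{-1/2}\min(1,a\xi^3)$.
Since $|x|=\frac2\pi\int_0^\infty(1-\cos\xi x)\xi^{-2}d\xi$, we obtain
$|\E\omega_t(x)-\Omega_t(x)|\le C$.

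Next, $\Var N=\sum_{i\ge x>j}K(i,j)^2$. The terms with $i>2a$ or $j<-2a$ contribute
$O(1)$. The uniform asymptotics of Bessel functions \cite[Chapter 11]{Ol} give
$|J_l|\lesssim D_l^{-1/4}$ and $|J_l'|\lesssim D_l^{1/4}/a$, where
$D_l=|a^2-l^2|+a^{4/3}$. For the remaining terms $|D_i-D_j|\le4a|i-j|$, so
\[ K(i,j)^2\lesssim J_i^2J_j^2+|i-j|^{-2}
+|i-j|^{-3/2}\big(\sqrt{a/D_i}+\sqrt{a/D_j}\,\big)~. \]
Summing and using the Cauchy--Schwarz inequality, we get $\Var N\lesssim\log n$. Finally,
$N$ is distributed as a sum of independent Bernoulli variables \cite{HKPV}, and
Bernstein's inequality applies.
\end{proof}

\subsubsection{}\label{loc}
The Markov correspondence turns this into a local law for $\mu_t$ (compare
\cite{Sod,Sn24}).

\begin{cor*}
For $0<t\le n$ and $\Im z>0$,
\[ \Upsilon_t(z):=-\log\big(w_t(z)G_t(z)\big)\prec\frac1{\Im z}~,\qquad
\sup_x\big|(\mu_t-\bar\mu_t)(-\infty,x]\big|\prec\frac1{\sqrt t}~. \]
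\end{cor*}

\begin{proof}
By (\ref{eq:markov}),
$\Upsilon_t(z)=-\frac12\int(\omega_t-\Omega_t)(x)(z-x)^{-2}dx$, which gives the first
bound. Let $y_0=1+\|\omega_t-\Omega_t\|_\infty$. For $y=\Im z\ge y_0$ we get
$|G_t-1/w_t|\lesssim y_0/(y\max(\sqrt t,y))$. Integrate this from $x+iy_0$ to
$x+i\infty$. It follows that the two distribution functions, convolved with the Poisson
kernel of width $y_0$, differ by $O(y_0t^{-1/2}\log n)$. The density of $\bar\mu_t$ is
at most $t^{-1/2}$, so the standard smoothing inequality removes the convolution.
\end{proof}

\subsection{Coupling with a Gaussian field}

\subsubsection{}\label{coup}
Divide $[0,n]\times[0,1]$ into equal cells by a grid with $\lfloor\sqrt n/h\rfloor$ rows
and as many columns. A cell has area $\asymp h^2$, and a column has duration
$\asymp h\sqrt n$. For a function $F$ of $(t,u)$, let $F^\sharp$ be the function which is
equal, on each cell, to the value of $F$ at the lower left corner of that cell.

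By the Koml\'os--Major--Tusn\'ady theorem \cite{KMT}, we can couple $\Pi$ with a white
noise $W$, independently in different cells $Q$, so that the centred variables
$e_Q=\wt\Pi(Q)-W(Q)$ satisfy $\|e_Q\|_p\le C_p\log n$ for all $p$. Integrals against
$\wt\Pi$ (respectively, $W$) are taken in the filtration generated by the past of $\Pi$
(respectively, $W$) and by both noises in the completed columns.

Let $\bar c_t$ be the quantile function of $\bar\mu_t$. For $|w|>\sqrt t$, set
\[ g^w_s(u)=\frac1{w+s/w-\bar c_s(u)}~,\qquad
\wt U_t(w)=\int_0^t\!\!\int_0^1g_s^w(u)\,W(ds\,du)~. \]
Expanding $g^w_s$ in Chebyshev polynomials of the second kind, we find
\begin{equation}\label{eq:covU}
\E\,\wt U_t(w)\wt U_t(w')=-\log\big(1-t/(ww')\big)~.
\end{equation}
This field will approximate
\[ U_t(z)=\log\Phi_t(z)-V_t(z)~,\qquad
V_t(z)=z\log w_t-w_t+t/w_t+\tfrac12\log2\pi~,\qquad\Im z>0~. \]
Note that $\partial_zV_t=\log w_t$ and $\partial_tV_t=1/w_t$. Since the particles are
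distinct points of a lattice, $(\log\Phi_t)'''=O((\Im z)^{-2})$ for $\Im z\ge1$. Hence
\begin{equation}\label{eq:Uprime}
U_t'(z)=\Upsilon_t(z)+O((\Im z)^{-2})\prec1/\Im z~.
\end{equation}

\subsubsection{}\label{ker}
In this paragraph and the next, $n/2\le t\le n$, $\sqrt t<|w|\le2\sqrt n$, and
$\phi=\arg w\in(0,\pi)$. We denote $z_s=w+s/w$ and $y_s=\Im z_s$, and assume that
\[ \mathfrak n:=y_t\sin\phi\ge h^3~. \]
From $y_s=(|w|-s/|w|)\sin\phi$ we have
\begin{equation}\label{eq:charint}
\int_0^t\frac{ds}{\sqrt s\,y_s^2}\lesssim\frac1{\mathfrak n}~.
\end{equation}

\begin{lemma*}
If $s\le t$ and $z-z_s\prec1/\sin\phi$, then
\[ \int_0^1\Big|\frac1{z-c_s(u)}-g_s^{w\sharp}(u)\Big|\,du
+\int_0^1\big|g_s^w(u)-g_s^{w\sharp}(u)\big|\,du\prec\frac h{\sqrt s\,y_s}~. \]
\end{lemma*}

\begin{proof}
By Corollary~\ref{loc},
$\int|z_s-c|^{-2}d\mu_s=|\Im G_s(z_s)|/y_s\prec\sin\phi/(\sqrt n\,y_s)$. Thus we may
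replace $z$ by $z_s$.

If two distribution functions differ by at most $\epsilon$, their quantile functions
satisfy $\int|F(c(u))-F(\bar c(u))|\,du\le\epsilon\int|F'|$. For $F(c)=1/(z_s-c)$ we
have $\int|F'|=\pi/y_s$. By Corollary~\ref{loc}, we may replace $c_s$ by $\bar c_s$.

Now round $s$ down to the grid. For $s\ge n/4$ this moves $z_s-\bar c_s(u)$ by $O(h)$,
at the cost $O(h/(\sqrt n\,y_s))$. For $s\le n/4$ we use
$|\partial_sg^w_s|\lesssim1/(n\sqrt s)$ and $y_s\lesssim\sqrt n$. Finally, rounding $u$
costs at most $Ch/\sqrt n$ times the total variation $\pi/y_s$.
\end{proof}

\subsubsection{}\label{field}
\begin{prop*}
In the setting of \ref{ker}, $U_t(z_t)=\wt U_t(w)+O_\prec(1/h)$.
\end{prop*}

The lines $z_s$ are the characteristics of Kerov's differential model of growth
\cite{Kbook}. We use them as in the study of Dyson Brownian motion \cite{HL}.

\begin{proof}
Let $f(z)=\int_{-1/2}^{1/2}(z+r)^{-1}dr$. A new box increases $\log\Phi(z)$ by $f(z-c)$.
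Hence $U_s(z_s)$ has the martingale part $\int f(z_s-c_s(u))\,d\wt\Pi$ and the drift
\[ \int f(z_s-c)\,d\mu_s(c)-\frac1w+\frac{U_s'(z_s)}w
=\frac{e^{-\Upsilon_s}-1+\Upsilon_s}{w}+O_\prec\Big(\frac1{\sqrt n\,y_s^2}\Big)
\prec\frac1{\sqrt n\,y_s^2}~. \]
By (\ref{eq:charint}), the drift contributes $O_\prec(1/\mathfrak n)$. By Stirling's
formula, $U_0(w)=O(1/\Im w)$.

The kernels $f(z_s-c_s)$, $g^w$ and $g^{w\sharp}$ are $O(1/y_s)$. By Lemma~\ref{ker} and
(\ref{eq:charint}), their mutual distances in $L^2(ds\,du)$ are
$\prec\sqrt{h/\mathfrak n}\le1/h$. Bernstein's inequality for martingales therefore lets
us use the kernel $g^{w\sharp}$ both in the martingale part and in $\wt U_t$. The
incomplete last column contributes $O_\prec(\sqrt{h/y_t})$ to either integral. On the
complete columns, the two integrals differ by
\[ \sum_Qg^{w\sharp}(Q)\,e_Q\prec\|g^{w\sharp}\|_2/h\prec1/h~. \]
Uniformity in $t$ and $w$ follows from a union bound over a net of mesh $n^{-10}$.
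\end{proof}

\section{Reduction to a Gaussian integral}\label{S:red}

\subsection{The Gaussian model}

\subsubsection{}\label{model}
Let $d=kh^4$ and $I=\{\phi\in(0,\pi):2\sqrt n|\cos\phi|\le2\sqrt n-d\}$, so that
$\eta\sin^2\phi\ge h^4/2$ on $I$. For $\phi\in I$, define
\[ w=\sqrt n\,e^{1/k+i\phi}~,\qquad z_t=w+t/w~,\qquad v=w_n(z_n-k)~. \]
Uniformly on $I$,
\begin{equation}\label{eq:v}
\log\frac vw=\frac{i+o(1)}{2\eta\sin\phi}~,\qquad
\log\frac{|v|}{\sqrt n}=\frac{1+o(1)}k~,\qquad \partial_\phi\log v=i+o(1)~.
\end{equation}
In particular, \ref{ker} and \ref{field} apply to both $w$ and $v$. We shall use the
entire cutoff functions
\[ \Theta_+(z)=\psi\Big(\frac{2\sqrt n-2d-z}{\eta h}\Big)~,\qquad
\Theta^k(z)=1-\Theta_+(z)-\Theta_+(k-z)~, \]
and the bound $|\psi(x+iy)|\le e^{y^2/2}\psi(x)$. Set
\begin{gather*}
a(\phi)=-\frac{\Theta^k(z_n)\,\partial_\phi z_n}{2\pi i\,k\,n^{k/2}}\,
e^{V_n(z_n)-V_n(z_n-k)}~,\qquad Y_t(\phi)=\wt U_t(w)-\wt U_t(v)~,\\
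\wt\rho_t(\phi)=a(\phi)\,e^{Y_t(\phi)-\frac12\E Y_t(\phi)^2}~,\qquad
\wt X_j=2\Re\int_Ie^{ij\phi}\,\wt\rho_n(\phi)\,d\phi~.
\end{gather*}
The exponent in $a$ equals $\int_{z_n-k}^{z_n}\log w_n$. Its real part is
$\frac k2\log n+1+o(1)$, and its derivative in $\phi$ is $(i+o(1))k$. Thus
$|a|\lesssim\eta\sin\phi$ and, locally uniformly in $\phi\in(0,\pi)$ and $x\in\mathbb R$,
\begin{equation}\label{eq:a}
\frac{|a(\phi)|}{\eta\sin\phi}\to\frac e\pi~,\qquad
\frac{a(\phi-x/k)}{a(\phi)}\to e^{-ix}~.
\end{equation}

\subsubsection{}\label{cov}
Let $C_t(\phi,\phi')=\E Y_t(\phi)\overline{Y_t(\phi')}$. Write $t=n(1-2s/k)$ and
$x=k(\phi-\phi')$. By (\ref{eq:covU}), $|\Im C_t|\le2\pi$ and
\begin{equation}\label{eq:C}
e^{C_t}-1=\frac{t(w-v)(\bar w'-\bar v')}{(w\bar w'-t)(v\bar v'-t)}
=O\Big(\frac{L^2}{\sin\phi\sin\phi'\,(1+s+|x|)^2}\Big)~.
\end{equation}
Where the right-hand side is small, so is $C_t$, by continuity in $t$. If $s=o(k)$ and
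$x=o(k\sin\phi)$, then
\begin{equation}\label{eq:Cloc}
e^{C_t}-1=\frac{(1+o(1))\,L^2}{4\sin^2\phi\,(2+2s+ix)^2}~.
\end{equation}
The identity in (\ref{eq:C}) without the bars, together with
$|ww'-t|\gtrsim n(\sin\phi+\sin\phi')$, gives $\E Y_t(\phi)Y_t(\phi')=O(h^{-8})$.
Abbreviating $Y=Y_n$, we deduce that, uniformly on $I$,
\begin{align}
\Var\Re Y(\phi)&=\ell-\log(4\sin\phi)+o(1)~,\label{eq:var}\\
D(\phi,\phi'):=\tfrac12\Var\Re\big(Y(\phi)-Y(\phi')\big)&\ge\log\min(1+|x|,L)-C~.
\label{eq:D}
\end{align}
The power series of (\ref{eq:covU}) also gives
\begin{equation}\label{eq:incr}
\E|Y_t(\phi)-Y_{t'}(\phi')|^2\lesssim k|t-t'|/n+k^2|\phi-\phi'|^2~.
\end{equation}

\subsubsection{}\label{red}
The goal of this section is the following statement.

\begin{prop*}
For any fixed $j\in\mathbb Z$,
$\ b^{-1}\big(\sum_yT_y^{k+j}(\lambda_{\mathsf t_m})-\wt X_j\big)\to0$ in probability.
\end{prop*}

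By (\ref{eq:frob}), the sum is $X(k+j)$ times a deterministic factor $1+o(1)$. It will
therefore remain to prove the two theorems for $\wt X_j$.

Write $k'=k+j$, and choose a grid time $t_0$ with
$\frac nk\log^2n\le n-t_0\le\frac{2n}k\log^2n$. For a bounded function $F$ on
$\mathbb Z+\frac12$, let $M_t[F]$, $t_0\le t\le n$, be the martingale part of
$\sum_yF(y)T_y^{k'}(\lambda_t)$, with $M_{t_0}[F]=0$. By (\ref{eq:gen}), there is no
drift when $F=1$. By (\ref{eq:crude}), the value of the sum at $t_0$ is negligible. Also,
$\mathsf t_m$ lies in the last column of the grid with probability $1-o(1)$. Thus we
have to study
\begin{equation}\label{eq:split}
M[1]=M[\Theta^{k'}]+M[\Theta_+]+M[\Theta_+(k'-\cdot)]
\end{equation}
at times in the last column.

\subsubsection{}\label{ito}
On the Gaussian side, let $\wt\kappa_t=g^w_t-g^v_t$ and
$\wt J_t(u)=2\Re\int_Ie^{ij\phi}\wt\rho_t\,\wt\kappa_t\,d\phi$. We claim that
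\begin{equation}\label{eq:ito}
\wt X_j-\int_{t_0}^n\!\int_0^1\wt J\,dW\longrightarrow0\quad\text{in probability.}
\end{equation}
By It\^o's formula, the difference is $2\Re\int_Ie^{ij\phi}\wt\rho_{t_0}d\phi$. The
integrand continues analytically in $w$ across the circle $|w|=\sqrt n$, because
$\wt U_{t_0}$ is analytic for $|w|>\sqrt{t_0}$. Push the arc to
$|w|=\sqrt n\exp(-\frac1{4k}\log^2n)$. There $|a|\le e^{-c\log^2n}$, while on the two
radial segments $|\Theta^k|\le e^{-n^c}$. The random factor has first absolute moment at
most $n^C$ throughout. This proves (\ref{eq:ito}).

\subsection{The bulk}

\subsubsection{}\label{mass}
Let $\mathfrak m_t(\phi)=\eta\sin\phi\,e^{\Re Y_t(\phi)}$, so that
$|\wt\rho_t|\lesssim\mathfrak m_t$, and let
\[ \mathcal M=\sup_{t_0\le t\le n}\frac1k\int_I\frac{\mathfrak m_t(\phi)^2}{\sin\phi}\,d\phi~. \]

\begin{lemma*}
For every $\epsilon>0$, $\P\{\mathcal M>n^\epsilon b^2\}\to0$.
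\end{lemma*}

\begin{proof}
Take a net of mesh $n^{1-\epsilon'}/k$ in $t$ and $n^{-\epsilon'}/k$ in $\phi$. By
(\ref{eq:incr}), on an overwhelming event $\mathcal M$ is at most a constant times the
sum of $(\mathfrak m_t/k)^2/\sin\phi$ over the net. Since $\alpha/2\le1$, the
$(\alpha/2)$-th moment of this sum is at most the sum of the moments. By (\ref{eq:var})
and (\ref{eq:exps}), the latter is bounded by
\[ n^{3\epsilon'}\,k\,L^{\alpha^2/2-\alpha}\int_I(\sin\phi)^{(\alpha-\alpha^2)/2}d\phi
=n^{3\epsilon'+o(1)}\,b^\alpha~. \qedhere\]
\end{proof}

\subsubsection{}\label{rho}
We have $M[\Theta^{k'}]=\int J\,d\wt\Pi$, where $J_t(u)$ is $-1/(k'n^{k'/2})$ times the
sum of the residues of $\Theta^{k'}(z)R^{k'}_{t-}(z)\kappa^{k'}(z,c_t(u))$. Write this
sum as an integral over the arc $\{z_t:\phi\in I\}$, prolonged by two horizontal rays,
and over its mirror image.

The rays are negligible. Indeed, $(\log R^{k'}_t)'=O(\log n)$ for $\Im z\ge1$, since the
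particles lie in a lattice. On the other hand, at a distance $r$ along a ray,
\[ |\Theta^{k'}|\lesssim\exp\big\{-(r+d/2)^2/(2\eta^2h^2)\big\}~,\qquad\text{and}\qquad
d/(\eta h)^2=h^2k^3/n\ge h~. \]
At the ends of the arc $\log(n^{-k'/2}|R_t^{k'}|)\prec1$, as the proof below shows. Hence
on an overwhelming event
\[ J_t(u)=2\Re\int_I\rho_{t-}\,\kappa_t\,d\phi+O(e^{-n^c})~, \]
where
\[ \rho_t=-\frac{\Theta^{k'}(z_t)R^{k'}_t(z_t)\,\partial_\phi z_t}{2\pi i\,k'\,n^{k'/2}}~,
\qquad\kappa_t=\kappa^{k'}(z_t,c_t(u))~. \]

\begin{lemma*}
For $t_0\le t\le n$ and $\phi\in I$,
\[ \rho_t-e^{ij\phi}\wt\rho_t^{\,\sharp}\prec\mathfrak m_t^\sharp/h~,\qquad
\wt\rho_t-\wt\rho_t^{\,\sharp}\prec\mathfrak m_t^\sharp/h~,\qquad
\int_0^1\big(|\kappa_t-\wt\kappa_t^\sharp|+|\wt\kappa_t-\wt\kappa_t^\sharp|\big)du
\prec\frac1{h^2\sqrt n}~. \]
\end{lemma*}

\begin{proof}
The second bound follows from (\ref{eq:incr}), since $\eta\ge h^3$. By (\ref{eq:v}),
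\begin{equation}\label{eq:shift}
(z_t-k')-(v+t/v)=(n-t)(1/v-1/w)-j\prec1/\sin\phi~.
\end{equation}
The third bound thus follows from (\ref{eq:kappa}) and Lemma~\ref{ker}.

We compare $\rho_t$ with $e^{ij\phi}\wt\rho_t$ factor by factor. By (\ref{eq:shift}),
(\ref{eq:Uprime}) and Proposition~\ref{field},
\[ U_t(z_t)-U_t(z_t-k')=Y_t+O_\prec(1/h)~. \]
Next, let $\zeta=\log(w_t(z_t-k')/w)=O(1/(\eta\sin\phi))$. Then
\[ \frac d{dt}\big[V_t(z_t)-V_t(z_t-k')\big]=\frac{1-e^{-\zeta}-\zeta}w~. \]
Hence the bracket changes by $O_\prec(1/(\eta\sin^2\phi))=O_\prec(h^{-4})$ on $[t_0,n]$.
At $t=n$, the passage from $k$ to $k'$ multiplies $n^{-k/2}e^{V_n(z_n)-V_n(z_n-k)}$ by
$e^{ij\phi}(1+O(1/h))$. Finally, $z_t-z_n\prec\eta$, so that
$\Theta^{k'}(z_t)-\Theta^k(z_n)\prec1/h$. The ratios
$\partial_\phi z_t/\partial_\phi z_n$ and $k'/k$ and the factor $e^{\frac12\E Y_t^2}$ are
all $1+O(1/h)$.
\end{proof}

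\subsubsection{}\label{bulk}
Let $\theta$ be one of the kernels $\kappa_t,\wt\kappa_t,\wt\kappa_t^\sharp$, or a
difference of two of them. Then
\[ \sup_u\int_I|\theta|\sin\phi\,d\phi\prec n^{-1/2}~,\qquad
\sup_\phi\int_0^1|\theta|\,du\prec n^{-1/2}~. \]
The first bound holds since $|\partial_\phi\Re z_t|\asymp\sqrt n\sin\phi$. The second
follows from the bound on the semicircle density and Lemma~\ref{rho}. By the
Cauchy--Schwarz inequality, for any $F$,
\[ \int_0^1\Big|\int_IF\theta\,d\phi\Big|^2du\prec
\frac1{\sqrt n}\int_I\frac{|F|^2}{\sin\phi}\Big(\int_0^1|\theta|\,du\Big)d\phi~. \]
Together with Lemma~\ref{rho}, this yields
\begin{equation}\label{eq:QV}
\int_0^1|\wt J^\sharp_t|^2du\prec\frac kn\,\mathcal M~,\qquad
\int_0^1\big(|J_t-\wt J_t^\sharp|^2+|\wt J_t-\wt J_t^\sharp|^2\big)du
\prec\frac kn\,\frac{\mathcal M+1}{h^2}~.
\end{equation}
Now write, with integrals over $[t_0,n]\times[0,1]$,
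\[ M_n[\Theta^{k'}]-\int\wt J\,dW=\int(J-\wt J^\sharp)\,d\wt\Pi
+\sum_Q\wt J^\sharp(Q)\,e_Q+\int(\wt J^\sharp-\wt J)\,dW~. \]
Each term is the final value of a martingale; the middle one is indexed by the columns.
By (\ref{eq:QV}), each has predictable quadratic variation $\prec(\mathcal M+1)/h^2$. So
does the part of $M[\Theta^{k'}]$ which comes from the last column, whose duration is
$O(\frac h\eta\cdot\frac nk)$. Lemma~\ref{mass}, Lenglart's inequality and (\ref{eq:ito})
now show that $(M_{\mathsf t_m}[\Theta^{k'}]-\wt X_j)/b\to0$ in probability.

\subsection{The edges}

\subsubsection{}
Transposition preserves the growth process and takes $T^{k'}_y$ to
$(-1)^{k'-1}T^{k'}_{k'-y}$. Hence the last two terms of (\ref{eq:split}) have the same
law up to sign. To finish the proof of Proposition~\ref{red}, we show that
$\sup_t|M_t[\Theta_+]|/b\to0$ in probability.

For integer $r$ with $2\sqrt n-3d\le r\eta\le2\sqrt n+2n^{1/5}$, let
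\[ F_r(y)=\Theta_+(y)\,\big(1-|y/\eta-r|\big)_+~. \]
The remainder $\Theta_+-\sum F_r$ has two parts. The left part is $O(e^{-n^c})$, so its
martingale is negligible by (\ref{eq:crude}), (\ref{eq:gen}) and Doob's inequality. By
(\ref{eq:gen}), the martingale of the right part vanishes identically if the first row
of $\lambda_n$ is shorter than $2\sqrt n+n^{1/5}$. This event has probability $1-o(1)$,
since the first row is $2\sqrt n+O(n^{1/6})$ in probability \cite{BDJ}.

Let $\mathcal W_r=\{y:|y-r\eta|\le\eta+1\}$, and define
\begin{gather*}
A_r(t)=\sum_{y\in\mathcal W_r}\big(|T_y^{k'}(\lambda_t)|+|T_y^{k'-1}(\lambda_t)|\big)~,\\
B_r^2=A_r(t_0)^2+A_r(n)^2+\frac kn\int_{t_0}^nA_r(t)^2dt~.
\end{gather*}

\subsubsection{}\label{frac}
\begin{lemma*}
Let $p=\sqrt2$. Then $\sum_r\E B_r^p\le h^C\big(L^{p-1}\sqrt\eta\big)^p\le n^{-c}\,b^p$,
where $C$ is an absolute constant and $c>0$.
\end{lemma*}

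\begin{proof}
By (\ref{eq:exps}), the second inequality holds for small $\delta$ provided that
$\sqrt2-\frac12<\alpha-\frac{\alpha^2}4$. This is true for $\sqrt2<\alpha\le2$.

By Lemma~\ref{rig}, on an overwhelming event every interval of length $3\eta$ to the
right of $2\sqrt n-4d$ contains at most $N=h^3\sqrt\eta$ particles. Let $\Psi$ be a
function of the diagram with values in $[0,1]$, and let $l\in\{k',k'-1\}$. The
Cauchy--Schwarz inequality and (\ref{eq:tilt}) give
\begin{equation}\label{eq:tilt2}
\E\Big(\sum_{y\in\mathcal W_r}|T^l_y|\Big)^2\Psi(\lambda_t)\lesssim
N^2\,\E\max_{y\in\mathcal W_r}\Psi(\lambda_t^{+y})+n^{-10}~.
\end{equation}
Here $\lambda^{+y}$ is obtained by moving a particle from $y-l$ to $y$, and the maximum
is over the $y$ for which this is possible.

Let $d_r=2\sqrt n-r\eta$. For the $O(n^{1/5}/\eta)$ indices with $d_r<n^{1/5}$ we take
$\Psi=1$ and get $\E B_r^p\prec N^p$.

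For the other indices, set
\begin{gather*}
y_r=h^4\big(\eta+(\sqrt n/d_r)^{1/2}\big)~,\qquad z=r\eta+iy_r~,\qquad \theta_r=k/y_r~,\\
\xi_t=\Re\big(U_t(z)-U_t(z-k)\big)~.
\end{gather*}
We need three properties of $\xi_t$, for $t_0\le t\le n$.

(i) Replacing $\lambda_t$ by $\lambda_t^{+y}$ multiplies $\Phi(z)$ by $(z-y+l)/(z-y)$.
Hence it increases $\xi_t$ by $2\log\theta_r+O(1)$.

(ii) $\xi_t-\xi_{t_0}\prec h^{-2}$. Indeed, by Corollary~\ref{loc}, both the drift and
the quadratic variation of $U_t(z)$ over $[t_0,n]$ are $\prec\eta/y_r\le h^{-4}$. The
same holds at $z-k$.

(iii) Up to $O_\prec(1/h)$, $\xi_t$ is a centred Gaussian variable of variance at most
$\log\theta_r$. Proposition~\ref{field} applies at $z$ and at $z-k$, since there
$\sin\arg w_t\gtrsim(d_r/\sqrt n)^{1/2}$. To bound the variance, let
$\zeta=\sqrt t/w_t(z)$ and $\zeta'=\sqrt t/w_t(z')$. By (\ref{eq:covU}), the covariance
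of $\Re\wt U_t$ at these two points is
\[ -\frac12\log|z-\bar z'|-\frac12\log\Big|\frac{1-\zeta\zeta'}{\zeta-\bar\zeta'}\Big|~, \]
up to terms which depend on one point only. The last logarithm is the Green function of
the disc minus that of the half-disc, hence a positive definite kernel. The variance is
therefore at most $\frac12\log(1+\theta_r^2/4)\le\log\theta_r$.

Let $Z_t$ be $e^{\xi_t}$ truncated to $[1,n]$, let $Z=\sup_tZ_t$, and let $q=2-p$. By (ii)
and (iii), $\E Z^p\lesssim\theta_r^{p^2/2}=\theta_r$. By (\ref{eq:tilt2}), (i) and (iii),
\[ \E A_r(t)^2Z_t^{-q}\lesssim N^2\theta_r^{-2q+q^2/2}=N^2/\theta_r~. \]
H\"older's inequality now gives
\[ \E B_r^p\le\big(\E B_r^2Z^{-q}\big)^{p/2}\big(\E Z^p\big)^{q/2}\prec N^p\theta_r^{1-p}~. \]
There are $O(h^4L)$ indices, and $\sum_r\theta_r^{1-p}\le h^CL^{2-p}$. Also
$n^{1/5}/\eta\le L^{2-p}$, because $kL^{-1/2}=n^{1/4}$. It remains to note that
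$2-p=p(p-1)$.
\end{proof}

\subsubsection{}
Since $|F_r(y+1)-F_r(y)|\lesssim1/\eta$, formula (\ref{eq:gen}) gives
$|M_n[F_r]|\lesssim B_r\log n$. Denote quadratic variation by $\mathrm{QV}$. By the
inequalities of Doob and of Burkholder--Davis--Gundy,
\[ \E\,\mathrm{QV}(M[F_r])^{p/2}\prec\E B_r^p~. \]

Call a new box \emph{close} to $r$ if its content $c$ is within $3\eta$ of $r\eta$ or of
$r\eta-k'$. Split $\sum_rM[F_r]=M'+M''$, where $M'$ is the compensated sum of the jumps
of each $M[F_r]$ due to boxes close to $r$. A box is close to $O(1)$ indices, so
$\mathrm{QV}(M')\lesssim\sum_r\mathrm{QV}(M[F_r])$. Consequently,
$\E\sup|M'|^p\prec\sum_r\E B_r^p$.

If the box is not close to $r$, then by (\ref{eq:kappa}) the jump of $M[F_r]$ is at most
$CA_r\kappa_r(c)$, where
\[ \kappa_r(c)=\frac1{\eta+|c-r\eta|}+\frac1{\eta+|c-r\eta+k'|}~. \]
We have $\sum_r\kappa_r\prec1/\eta$ and, by Corollary~\ref{loc},
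$\int\kappa_r\,d\mu_t\prec1/\sqrt n$. Hence the predictable quadratic variation of $M''$
is
\[ \prec\frac1{\eta\sqrt n}\sum_r\int_{t_0}^nA_r^2\,dt\le\sum_rB_r^2
\le\Big(\sum_rB_r^p\Big)^{2/p}~. \]
By Lemma~\ref{frac}, both $\sup|M'|$ and $\sup|M''|$ are $o(b)$ in probability.
Proposition~\ref{red} is proved. \qed

\section{Limit laws}\label{S:lim}

In this section $P(\phi)=\sum_j\tau_je^{ij\phi}$.

\subsection{The stable regime}\label{s:stable}

\subsubsection{}
Let $\frac13<\gamma<\frac12$. Set $\beta=\log(bL)/\ell$; then $\beta\to\alpha$ and
$ke^{-\beta^2\ell/2}=\sqrt\ell$. Let $\Xi(\phi)=Y(\phi)+\log(\sin\phi/(bL))$. Then
\[ S:=\frac1b\sum_j\tau_j\wt X_j=\Re\int_IA(\phi)\,e^{\Xi(\phi)}\,k\,d\phi~,\qquad
A=\frac{2Pa\,e^{-\frac12\E Y^2}}{\eta\sin\phi}~. \]
By (\ref{eq:a}), $A$ is bounded and $|A|\to\frac{2e}\pi|P|$. Let $p_\phi$ be the density
of $\Re\Xi(\phi)$. By (\ref{eq:var}),
\begin{equation}\label{eq:dens}
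k\,\E e^{\beta\Re\Xi}\lesssim\sqrt\ell~,\qquad kp_\phi(r)\lesssim e^{-\beta r}~,\qquad
kp_\phi(r)\to\nu(\phi)e^{-\alpha r}~,
\end{equation}
where the two bounds are uniform, and
$\nu(\phi)=(2\pi)^{-1/2}\,2^{-\alpha^2}(\sin\phi)^{\alpha-\alpha^2/2}$.

For $u\ge0$, let $f_u(\xi)=e^\xi(1-\psi(\Re\xi+u))$, and let $S_u$ be obtained from $S$ by
replacing $e^\Xi$ with $f_u(\Xi)$. Thus $S_u$ collects the high peaks of the field.

\subsubsection{}\label{small}
\begin{lemma*}
$\limsup_{n\to\infty}\E|S-S_u|^2\lesssim e^{-(2-\alpha)u}\max|P|^2$.
\end{lemma*}

\begin{proof}
Let $F(\xi)=e^\xi\psi(\Re\xi+u)$ and $q=1-\beta/2>0$. Primes denote values at $\phi'$.
Insert
\[ \psi(r)=\frac1{2\pi}\int e^{(q+is)^2/2-(q+is)r}\,\frac{ds}{q+is} \]
into both factors of $\E F(\Xi)\overline{F(\Xi')}$. For jointly Gaussian real $N,N'$ one
has $|\E e^{N+iN'}|=e^{-\frac12\Var N'}\,\E e^N$. Hence
\[ |\E F(\Xi)\overline{F(\Xi')}|\lesssim e^{-2qu}\;\E e^{\frac\beta2\Re(\Xi+\Xi')}
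\iint e^{-\frac12(s^2+s'^2+\Var N')}ds\,ds'~, \]
where $N'=\Im(Y-Y')-s\Re Y-s'\Re Y'$. By (\ref{eq:dens}), the expectation on the right is
$\lesssim k^{-1}\sqrt\ell\,e^{-\beta^2D/4}$. By \ref{cov},
\[ \Var N'=2D+\Var(s\Re Y+s'\Re Y')+O(1+|s|+|s'|)~. \]
As $\Var\Re Y\ge\ell-C$, the double integral is $\lesssim e^{-D}/\sqrt\ell$. Using
(\ref{eq:D}), we conclude that
\[ \frac{\E|S-S_u|^2}{\max|P|^2}\lesssim e^{-2qu}\iint e^{-(1+\beta^2/4)D}\,k\,d\phi\,d\phi'
\lesssim e^{-2qu}\big(1+kL^{-1-\beta^2/4}\big)~. \]
The last term is $L^{\alpha^2/4-1+o(1)}=o(1)$.
\end{proof}

\subsubsection{}\label{palm}
We now look at the field from one of its peaks, as in the theory of tail processes
\cite{BaS}. Let $\mathsf w$ be a standard complex white noise, and let
\begin{gather*}
B(x)=\int_0^\infty(e^{i\sigma x}-1)\,e^{-\sigma}\sqrt{2/\sigma}\;\mathsf w(d\sigma)~,\\
\mathcal Y(x)=B(x)-\alpha\log(1-ix/2)~,\qquad \xi(x)=r+i\vartheta-ix+\mathcal Y(x)~.
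\end{gather*}
Here $\vartheta$ is uniform modulo $2\pi$ and independent of $B$. Set
$\Sigma_u(\xi)=\Re\int f_u(\xi(x))\,dx$.

\begin{lemma*}
There is $c>0$ such that, almost surely, $\Re\mathcal Y(x)\le-c\log|x|$ for all large
$|x|$. For fixed $\phi\in(0,\pi)$, $r$, $u$ and $\tau$,
\begin{multline*}
\E\Big[\Re\big(A(\phi)f_u(\Xi(\phi))\big)\,e^{i\tau S_u}\ \Big|\ \Re\Xi(\phi)=r\Big]\\
=\E\Big[\mathsf a\Re f_u(\xi(0))\,e^{i\tau\mathsf a\Sigma_u(\xi)}\Big]\ \E e^{i\tau S_u}+o(1)~,
\end{multline*}
where $\mathsf a=\mathsf a(\phi)=\frac{2e}\pi|P(\phi)|$.
\end{lemma*}

\begin{proof}
The conditioned field can be realised as
\[ \Xi^*(\phi')=\Xi(\phi')+\beta^*\Cov\big(Y(\phi'),\Re Y(\phi)\big)~,\qquad
\beta^*=\frac{r-\Re\Xi(\phi)}{\Var\Re Y(\phi)}~, \]
and $\beta^*\to\alpha$ in probability. Write $\phi'=\phi-x/k$, fix a large $K$, and
divide the integral $S_u$ into three zones.

\emph{The zone $|x|\le K$.} By (\ref{eq:Cloc}) and (\ref{eq:incr}),
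$\Xi^*(\phi')-\Xi^*(\phi)$ converges in distribution to $\mathcal Y$ in $C[-K,K]$. The
variance of $\Im Y(\phi)$ diverges, whereas its covariances with the increments stay
bounded. Hence the phase at $\phi$ becomes uniform and independent of $\mathcal Y$. By
(\ref{eq:a}), $(\Xi^*+i\arg a)(\phi')$ converges to $\xi(x)$ modulo $2\pi i$.

\emph{The zone $K<|x|\le Lh$.} By (\ref{eq:D}),
\begin{equation}\label{eq:spine}
\Re\Xi^*(\phi')\le r+\Re\big(Y(\phi')-Y(\phi)\big)-\beta^*\log\min(|x|,L)+C
\end{equation}
with probability $1-o(1)$. Consider a shell $e^l\le|x|\le e^{l+1}\le c'L$, where $c'$ is
a small constant. By (\ref{eq:Cloc}), the increments of $\Re Y$ on $|x|\le e^{l+1}$ have
variance at most $2l+C$. Compare the values at the integer points of the shell with
independent variables. The Sudakov--Fernique inequality bounds the expected maximum of
$\Re(Y(\phi')-Y(\phi))$ over these points by $\sqrt2\,l+C$. By Gaussian concentration
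and (\ref{eq:incr}), the supremum over the shell exceeds $(\sqrt2+\epsilon)l$ with
probability at most $C_\epsilon e^{-c_\epsilon l}$. For $c'L/e\le|x|\le Lh$, a union
bound using (\ref{eq:var}) and (\ref{eq:incr}) shows that the supremum is at most
$(\sqrt2+\epsilon)\log(Lh)$ with probability $1-o(1)$.

Now $\alpha>\sqrt2$, and $\delta$ is small. Therefore (\ref{eq:spine}) gives
$\Re\Xi^*\le-c\log|x|$ in the whole zone, with a probability which tends to one as
$n\to\infty$ and then $K\to\infty$. The same bound on the shells proves the first
assertion of the lemma. Since $f_u(\xi)$ decays faster than any exponential as
$\Re\xi\to-\infty$, this zone is negligible.

\emph{The zone $|x|>Lh$.} By \ref{cov}, the field here has covariance $O(h^{-2})$ with
the field in the first zone. Thus $\Xi^*-\Xi\to0$ uniformly, in probability. The same
holds for the projection of $\Xi$ on the span of $\Im Y(\phi)$ and of finitely many
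increments from the first zone. By (\ref{eq:dens}),
\[ \E\int_I\sup_{|\zeta|\le1}|\nabla f_u(\Xi+\zeta)|\,k\,d\phi'\le C_u~, \]
so such modifications change the integral by $o(1)$. The contribution of this zone is
therefore asymptotically independent of the first zone, and is unaffected by the
conditioning. Without the conditioning, it differs from $S_u$ by $O(Lh/k)=o(1)$ in $L^1$.
\end{proof}

\subsubsection{}\label{levy}
Let $\mathbf M$ be the image of $e^{-\alpha r}dr\otimes\P$ under the map to $\xi$. By
(\ref{eq:dens}) and the analysis of the first zone, $k$ times the law of
$(\Xi+i\arg a)(\phi-\cdot/k)$ converges to $\nu(\phi)\mathbf M$ on sets where $\Re\xi(0)$
is bounded. The limit does not change if $\phi$ is replaced by $\phi-x_0/k$. Hence
$\mathbf M$ is invariant under translations of $x$ (compare \cite{KSdH}).

Fix $\mathsf p>1/c$, so that
$\mathcal N=\int e^{\mathsf p\Re\mathcal Y(x)}dx$ is almost surely finite, and set
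\[ \Lambda_u(\mathsf a)=\int\frac{1-\cos(\mathsf a\Sigma_u)}{\mathcal N}\,d\mathbf M~. \]
Insert $1=\int e^{\mathsf p\Re\xi(x)}dx\big/\!\int e^{\mathsf p\Re\xi}$ into the first
integral below, and translate by $x$. This gives
\[ \int\Re f_u(\xi(0))\sin(\mathsf a\Sigma_u)\,d\mathbf M
=\int\frac{\Sigma_u\sin(\mathsf a\Sigma_u)}{\mathcal N}\,d\mathbf M=\Lambda_u'(\mathsf a)~. \]
The integrals converge absolutely, because $\int|f_u(r)|e^{-\alpha r}dr<\infty$.

Now differentiate $\E e^{i\tau S_u}$ in $\tau$, and condition on $\Re\Xi(\phi)$ under the
integral over $\phi$. Lemma~\ref{palm}, dominated convergence by (\ref{eq:dens}), and the
symmetry $\vartheta\mapsto\vartheta+\pi$ yield
\[ \frac d{d\tau}\E e^{i\tau S_u}
=-\E e^{i\tau S_u}\int_0^\pi\mathsf a\,\Lambda_u'(\tau\mathsf a)\,\nu\,d\phi+o(1)~, \]
with a bounded error. Consequently,
\begin{equation}\label{eq:Su}
\E e^{iS_u}\longrightarrow\exp\Big\{-\int_0^\pi\Lambda_u(\mathsf a(\phi))\,\nu(\phi)\,d\phi\Big\}~.
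\end{equation}
A shift of $r$ shows that
\begin{equation}\label{eq:scale}
\Lambda_u(\mathsf a)=e^{\alpha u}\Lambda_0(\mathsf ae^{-u})~.
\end{equation}

First take $P$ to be a small positive constant. By Lemma~\ref{small}, the right-hand side
of (\ref{eq:Su}) converges as $u\to\infty$, and the limit is close to one. By
(\ref{eq:scale}), the limit
\[ \Lambda=\lim_{\mathsf a\downarrow0}\mathsf a^{-\alpha}\Lambda_0(\mathsf a)\in[0,\infty) \]
exists. Hence $\Lambda_u(\mathsf a)\to\Lambda\mathsf a^\alpha$ locally uniformly. For
general $P$, Lemma~\ref{small} and (\ref{eq:Su}) then give
\[ \E e^{iS}\longrightarrow\exp\Big\{-\Lambda\int_0^\pi\mathsf a(\phi)^\alpha\,\nu(\phi)\,d\phi\Big\}~. \]
In view of Proposition~\ref{red}, this is (\ref{eq:main}).

\subsubsection{}
It remains to show that $\Lambda>0$, that is, that the oscillation does not cancel the
contribution of a peak. Let $Z_u(\mathcal Y)=\int f_u(\mathcal Y(x)-ix)\,dx$, so that
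$\Sigma_u=\Re(e^{r+i\vartheta}Z_{u+r})$. Suppose that $\Lambda=0$. Then
$\Lambda_u(1)\to0$. Averaging over $\vartheta$ and over $r\in[0,1]$, we find
$u_i\to\infty$ such that $Z_{u_i}(\mathcal Y)\to0$ in probability.

The Cameron--Martin space of $B$ consists of the functions which are holomorphic in
$\Im x>-1$, have a finite Dirichlet integral there, and vanish at $0$. For small
$\epsilon>0$ it contains $\log(1+\theta)$, where
\[ \theta(x)=\epsilon\big[(1-ix/2)^{-2}-(1-ix/2)^{-3}\big]~. \]
Hence also $Z_{u_i}(\mathcal Y+\log(1+\theta))\to0$ in probability. Subtract the two
relations. Since $e^{\mathcal Y}$ is bounded and $\theta$ is integrable, dominated
convergence gives
\[ \int e^{\mathcal Y(x)-ix}\,\theta(x)\,dx=0\quad\text{almost surely.} \]
On the other hand, $\E|e^{\mathcal Y(x)}|=(1+x^2/4)^{(1-\alpha)/2}\le1$ and
$\E e^{\mathcal Y(x)}=(1-ix/2)^{-\alpha}$. Fourier inversion for the Gamma distribution
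gives $\int e^{-ix}(1-ix/2)^{-s}dx=2\pi\,2^se^{-2}/\Gamma(s)$. The expectation of the
left-hand side is therefore
\[ \frac{2\pi\epsilon\,2^{\alpha+2}e^{-2}}{\Gamma(\alpha+2)}\Big(1-\frac2{\alpha+2}\Big)\ne0~. \]
This contradiction completes the proof of Theorem~\ref{s:stable}. \qed

\subsection{The critical window}\label{s:crit}

\subsubsection{}
Let $\gamma=\frac13$, and let $\mathcal Q$ be the quadratic variation of the martingale
$2\Re\int_IP\wt\rho_t\,d\phi$ over $[t_0,n]$. We shall show that, in probability,
\begin{equation}\label{eq:Qgoal}
\frac{\mathcal Q}k\longrightarrow\psi\big(\varsigma\sqrt{27/2}\big)\;
\frac1\pi\int_0^\pi|P|^2d\phi=\psi\big(\varsigma\sqrt{27/2}\big)\sum_j\tau_j^2~.
\end{equation}
Theorem~\ref{s:crit} then follows from Proposition~\ref{red}, (\ref{eq:ito}), and the
central limit theorem for continuous martingales. We have
\[ \mathcal Q=2\Re\int_{t_0}^n\!\iint_{I^2}\Big[P\bar P'\,\wt\rho_t\overline{\wt\rho_t'}\,\partial_tC_t
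+PP'\,\wt\rho_t\wt\rho_t'\,\partial_t\E Y_tY_t'\Big]d\phi\,d\phi'\,dt~, \]
where primes denote values at $\phi'$. In the variables $s,x$ of \ref{cov}, formula
(\ref{eq:C}) gives
\[ \E|\wt\rho_t\wt\rho_t'|\lesssim\frac{k^2}{(1+s)\min(L,1+s+|x|)}~. \]
Since $|\partial_t\E Y_tY_t'|\lesssim1/(n\sin\phi)$, the second term in the brackets
contributes $o(k)$ in $L^1$. Next,
\[ \partial_tC_t=\frac1{w\bar w'-t}+\frac1{v\bar v'-t}-\frac1{w\bar v'-t}-\frac1{v\bar w'-t}~. \]
Thus $\int|\partial_tC_t|\,d\phi'\lesssim n^{-1}\log n$, and the region $|x|>L/4$
contributes $o(k)$ as well. For $|x|\le L/4$ we have
$|\partial_tC_t|\lesssim\frac kn(1+s+|x|)^{-1}$. So the integrand of $\mathcal Q/k$ with
respect to $ds\,dx\,d\phi$ is bounded in $L^1(\P)$ by the integrable function
\[ C\,(1+s)^{-1}(1+s+|x|)^{-2}~. \]
By (\ref{eq:a}) and (\ref{eq:Cloc}), the mean of the integrand converges to
$\frac{2e^2}{\pi^2}|P|^2\Re[e^{ix}(2+2s+ix)^{-3}]$. The integral of this limit is
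$\frac1\pi\int_0^\pi|P|^2d\phi$.

\subsubsection{}
Fix $s$, $x$, and a compact interval $I'\subset(0,\pi)$. Let $N(\phi)$ be the variable
$\wt\rho_t(\phi)\overline{\wt\rho_t(\phi-x/k)}$ divided by its mean. By the above, it
suffices to prove that
\begin{equation}\label{eq:lln}
\int_{I'}|P|^2N\,d\phi\longrightarrow\psi\big(\varsigma\sqrt{27/2}\big)\int_{I'}|P|^2d\phi
\end{equation}
in probability, and that the convergence is in $L^1$ on an event of probability $1-o(1)$
which does not depend on $s$ and $x$.

Up to a bounded factor, $N$ is $L^{-2}e^{2\Re Y(\phi)}$ times the exponential of local
increments of $Y_t$. These increments have bounded variance, and bounded covariance with
any value of $Y$. Let $r_\pm=\ell+\frac12\log k\pm\ell^{1/4}$, and split the integral
according to the value of $\Re Y(\phi)$.

The supremum of $e^{2\Re Y}$ over an interval of length $1/k$ has mean $O(L^2)$. Hence
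the event $\{\sup_{I'}\Re Y\le r_+\}$ fails with probability
$O(kL^2e^{-2r_+})=o(1)$.

Under the measure tilted by $|N|$, the variable $\Re Y(\phi)$ is Gaussian with mean
$2\ell+O(1)$ and variance $\ell+O(1)$. After standardisation it is asymptotically
independent of the phase of $N$. Hence the range $r_-<\Re Y\le r_+$ contributes $o(1)$ in
$L^1$. Moreover, $N_-=N\mathbf 1\{\Re Y\le r_-\}$ satisfies
\[ \E N_-=\psi\Big(\frac{\ell-\frac12\log k}{\sqrt\ell}\Big)+o(1)
\longrightarrow\psi\big(\varsigma\sqrt{27/2}\big)~. \]

Finally, consider the covariance of $N_-(\phi)$ and $N_-(\phi'')$. If
$k|\phi-\phi''|>Lh$, it is $o(1)$, by (\ref{eq:C}) and the same tilting. If
$L\le k|\phi-\phi''|\le Lh$, it is $O(1)$, and such pairs have measure $o(1)$. If
$k|\phi-\phi''|\le L$, then
\[ \E|N_-N_-''|\lesssim L^{-4}e^{2r_-}\,\E e^{\Re(Y+Y'')}
\lesssim k\,e^{-2\ell^{1/4}}e^{-D(\phi,\phi'')}~. \]
By (\ref{eq:D}), these pairs contribute $O(\ell e^{-2\ell^{1/4}})+o(1)$ to the variance
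of $\int_{I'}|P|^2N_-\,d\phi$. This variance therefore tends to zero, which proves
(\ref{eq:lln}), (\ref{eq:Qgoal}) and Theorem~\ref{s:crit}. \qed

\subsection{Some comments}

\subsubsection{}
The proofs of (\ref{eq:kerov}) in \cite{Hora,IO,Sn06} rely on the convergence of
moments. That method cannot give Theorem~\ref{s:stable}: there, the second moment of
$X(k)/b$ grows as a power of $n$, and is carried by a set of diagrams of vanishing
Plancherel measure.

\subsubsection{}
The constant $c_\alpha=(2e/\pi)^\alpha(2\pi)^{-1/2}2^{-\alpha^2}\Lambda$ is expressed in
\ref{levy} in terms of the field $\mathcal Y$. We do not know a closed formula for it.

\subsubsection{}
We have treated neither $\gamma<\frac13$ nor the endpoint $\gamma=\frac12$. For
$k\asymp\sqrt n$ the whole contour lies on the scale of the lattice, and $\alpha$ reaches
$\sqrt2$, where the argument of \ref{palm} breaks down. For $k\ge(4+\epsilon)\sqrt n$
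the character vanishes with probability $1-o(1)$, since a typical diagram has no hook of
that length \cite{BDJ}.

\begin{thebibliography}{99}\small
\bibitem{AN} C.~Atherfold, J.~Najnudel, The Fourier coefficients of the critical
holomorphic multiplicative chaos, arXiv:2508.13849.
\bibitem{BDJ} J.~Baik, P.~Deift, K.~Johansson, On the distribution of the length of the
longest increasing subsequence of random permutations, J. Amer. Math. Soc. 12 (1999).
\bibitem{BaS} B.~Basrak, J.~Segers, Regularly varying multivariate time series,
Stochastic Process. Appl. 119 (2009).
\bibitem{BBM} G.~Ben Arous, L.~Bogachev, S.~Molchanov, Limit theorems for sums of random
exponentials, Probab. Theory Related Fields 132 (2005).
\bibitem{Bi} Ph.~Biane, Characters of symmetric groups and free cumulants, Lecture Notes
in Math. 1815, Springer, 2003.
\bibitem{BS} L.~Bogachev, Z.~Su, Gaussian fluctuations of Young diagrams under the
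Plancherel measure, Proc. R. Soc. A 463 (2007).
\bibitem{BOO} A.~Borodin, A.~Okounkov, G.~Olshanski, Asymptotics of Plancherel measures
for symmetric groups, J. Amer. Math. Soc. 13 (2000).
\bibitem{BKL} A.~Bovier, I.~Kurkova, M.~L\"owe, Fluctuations of the free energy in the
REM and the $p$-spin SK models, Ann. Probab. 30 (2002).
\bibitem{FS} V.~F\'eray, P.~\'Sniady, Asymptotics of characters of symmetric groups
related to Stanley character formula, Ann. of Math. 173 (2011).
\bibitem{Har} A.~Harper, Moments of random multiplicative functions, I, Forum Math. Pi 8
(2020).
\bibitem{Hora} A.~Hora, Central limit theorem for the adjacency operators on the infinite
symmetric group, Comm. Math. Phys. 195 (1998).
\bibitem{HKPV} J.~B.~Hough, M.~Krishnapur, Y.~Peres, B.~Vir\'ag, Determinantal processes
and independence, Probab. Surv. 3 (2006).
\bibitem{HL} J.~Huang, B.~Landon, Rigidity and a mesoscopic central limit theorem for
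Dyson Brownian motion for general $\beta$ and potentials, Probab. Theory Related Fields
175 (2019).
\bibitem{IO} V.~Ivanov, G.~Olshanski, Kerov's central limit theorem for the Plancherel
measure on Young diagrams, arXiv:math/0304010.
\bibitem{Joh} K.~Johansson, Discrete orthogonal polynomial ensembles and the Plancherel
measure, Ann. of Math. 153 (2001).
\bibitem{KK} Z.~Kabluchko, A.~Klimovsky, Complex random energy model: zeros and
fluctuations, Probab. Theory Related Fields 158 (2014).
\bibitem{KSdH} Z.~Kabluchko, M.~Schlather, L.~de Haan, Stationary max-stable fields
associated to negative definite functions, Ann. Probab. 37 (2009).
\bibitem{K93} S.~Kerov, Gaussian limit for the Plancherel measure of the symmetric group,
C. R. Acad. Sci. Paris S\'er. I 316 (1993).
\bibitem{Kbook} S.~Kerov, Asymptotic representation theory of the symmetric group and its
applications in analysis, Amer. Math. Soc., 2003.
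\bibitem{KMT} J.~Koml\'os, P.~Major, G.~Tusn\'ady, An approximation of partial sums of
independent RV's, and the sample DF. II, Z. Wahrsch. Verw. Gebiete 34 (1976).
\bibitem{MRV} T.~Madaule, R.~Rhodes, V.~Vargas, The glassy phase of complex branching
Brownian motion, Comm. Math. Phys. 334 (2015).
\bibitem{NPS} J.~Najnudel, E.~Paquette, N.~Simm, Secular coefficients and the holomorphic
multiplicative chaos, Ann. Probab. 51 (2023).
\bibitem{Ol} F.~W.~J.~Olver, Asymptotics and special functions, Academic Press, 1974.
\bibitem{ST} G.~Samorodnitsky, M.~Taqqu, Stable non-Gaussian random processes, Chapman \&
Hall, 1994.
\bibitem{Sn06} P.~\'Sniady, Gaussian fluctuations of characters of symmetric groups and
of Young diagrams, Probab. Theory Related Fields 136 (2006).
\bibitem{Sn24} P.~\'Sniady, Modulus of continuity of Kerov transition measure for
continual Young diagrams, arXiv:2405.07091.
\bibitem{Sod} S.~Sodin, Fluctuations of interlacing sequences, arXiv:1610.02690.
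\end{thebibliography}

\end{document}
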